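# Kontsevich formality fails for orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite group $G$ act faithfully and linearly on $V$, with determinants $\pm1$. We prove that the Hochschild dg Lie algebra of $\mathbb C[V]\rtimes G$ is formal if and only if its cohomology has no twisted sectors. In particular it is never formal for $1\ne G\subset SL(V)$. We construct a noncommutative Poisson structure on $k[x,y,z]\rtimes\mathbb Z/2$ that has no quantization. In the positive direction, we prove the Dolgushev–Etingof conjecture that deformations of quantized symplectic orbifolds are unobstructed.

## 1. Introduction

Let $G\subset GL(V)$ be finite and let $A=\mathbb C[V]\rtimes G$. A *noncommutative Poisson structure* on $A$ is a class $\Pi\in HH^2(A)$ with $[\Pi,\Pi]=0$. A *quantization* of $\Pi$ is a formal deformation of $A$ with first-order class $\Pi$. Every $\Pi$ has a quantization if the Hochschild dg Lie algebra of $A$ is *formal*, that is, quasi-isomorphic to its cohomology. For $G=1$, formality is Kontsevich's theorem [K].

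For $G\neq1$, the cohomology can have *twisted sectors*, indexed by the elements $g\ne1$. These give rise to symplectic reflection algebras, graded Hecke algebras and Drinfeld orbifold algebras. Does Kontsevich's theorem extend to them?

### Previous results

The question was raised in [NPPT], and the quantization of general Poisson orbifolds is described as unsolved in [SSS].

* For constant and linear brackets, quantization is a Poincaré–Birkhoff–Witt problem. Etingof and Ginzburg [EG] treated symplectic reflection algebras. Shepler and Witherspoon [SW] gave PBW criteria that remain valid in modular characteristic.
* Halbout, Oudom and Tang [HOT] quantized all constant Poisson structures on real linear orbifolds. They also quantized all linear ones when $G$ is abelian or preserves a complex structure. They regarded this as "strong evidence" for formality.
* Negron and Witherspoon [NW] computed the bracket on $HH^\bullet(A)$.
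* Negron and Schedler [NS] disproved formality for the *cup product* on projective Calabi–Yau quotients by non-free actions. They asked whether formality for the *Lie* structure of orbifolds is also obstructed.
* Dolgushev and Etingof [DE] conjectured that deformations of a quantized *symplectic* orbifold are unobstructed. This was known for linear actions [EG] and cotangent bundles [E], and partially for $\mathbb Z/2$-orbifolds in the smooth setting [HT].

### New results

**Theorem A.** *Let $V$ be a finite-dimensional complex vector space, and let $G\subset GL(V)$ be finite with $\det G\subset\{\pm1\}$. The following are equivalent.*

1. *The Hochschild dg Lie algebra of $\mathbb C[V]\rtimes G$ is formal.*
2. *All twisted sectors of $HH^\bullet(\mathbb C[V]\rtimes G)$ vanish.*
3. *Every $g\ne1$ commutes with an element of $G$ of determinant $-1$ that fixes $V^g$ pointwise.*

The hypothesis covers all real, symplectic and volume-preserving linear actions. Formality thus fails for every nontrivial subgroup of $SL(V)$. It also fails for every nonabelian finite Coxeter group: take for $g$ a rotation of order at least $3$ in a rank-two parabolic subgroup. The determinant hypothesis is used for (1)$\Rightarrow$(2), in Lemma 2. We do not settle that implication for all other groups.

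Non-formality does not by itself rule out quantization, but quantization fails too.

**Theorem B.** *Let $k$ be a field of characteristic different from $2$. Let $g$ act on $k[x,y,z]$ by $(x,y,z)\mapsto(-x,-y,z)$. Then*
$$\{x,y\}=x^4+g,\qquad \{z,x\}=xy^2,\qquad \{z,y\}=y^3$$
*is a noncommutative Poisson structure on $k[x,y,z]\rtimes\langle g\rangle$ that has no quantization.*

Dimension three is the smallest possible when $|G|$ is invertible, since $HH^3=0$ in lower dimension.

**Theorem C (the Dolgushev–Etingof conjecture).** *Let a finite group $G$ act faithfully and symplectically on a connected smooth affine symplectic variety $X$ over $\mathbb C$. Let $\mathcal O_\hbar$ be a $G$-invariant deformation quantization of $\mathcal O(X)$. Then the $\hbar$-adically continuous deformations of $\mathcal O_\hbar[\hbar^{-1}]\rtimes G$ are unobstructed. There is a universal deformation over the formal neighbourhood of $0$ in the Chen–Ruan cohomology group $H^2_{CR}(X/G)((\hbar))$.*

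Theorems A and B have a common geometric source. The twisted class in Theorem B smooths the quotient singularity at second order [CBH, EG]. The bracket on cohomology does not detect this, and structures that commute with the twisted class need not survive the smoothing.

Sections 2–4 prove Theorem A. Sections 5 and 6 prove Theorems B and C, and each has its own notation. We use Hochschild degrees throughout, so brackets have degree $-1$ and Maurer–Cartan elements have degree $2$. Signs that play no role are written $\pm$.

## 2. Twisted sectors and a generic potential

Put $S=\mathbb C[V]$, $R=S^G$, $A=S\rtimes G$ and $N=\dim V$. We use the Hochschild complex of $A$ relative to $\mathbb CG$, namely
$$\mathsf C=C^\bullet(S,A)^G.$$
It is closed under the brace operations and quasi-isomorphic to the full Hochschild complex. It splits as $\mathsf C_{\rm un}\oplus\mathsf C_{\rm tw}$, according to whether values lie in $S$ or in $\bigoplus_{g\ne1}Sg$. Its cohomology $H=H_{\rm un}\oplus H_{\rm tw}$ is [F, GK]
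$$H^p=\Big(\bigoplus_{g\in G}\mathbb C[V^g]\otimes\textstyle\bigwedge^{p-\operatorname{codim}V^g}V^g\otimes\det(V/V^g)\Big)^G.\tag{2.1}$$
By [NW], the bracket is computed by taking Schouten brackets of $g$- and $h$-components and projecting to the $gh$-summand. It is additive for the grading by $\operatorname{codim}V^g$.

Let $K_g$ be the group of elements that commute with $g$ and fix $V^g$ pointwise. It acts on the $g$-summand of (2.1) by the determinant, so the sector of $g$ vanishes unless $K_g\subset SL(V)$. Conversely, suppose $K_g\subset SL(V)$. The group $Z_G(g)/K_g$ acts faithfully on $V^g$, so each of its characters occurs in $\mathbb C[V^g]$. The sector is then nonzero in degree $\operatorname{codim}V^g$. This proves (2)$\Leftrightarrow$(3) in Theorem A.

If $H_{\rm tw}=0$, then $C^\bullet(S,S)^G\subset\mathsf C$ is a quasi-isomorphism of dg Lie algebras. Kontsevich's formality morphism is $GL(V)$-equivariant, so it restricts to invariants. This proves (2)$\Rightarrow$(1).

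**From now on assume $H_{\rm tw}\ne0$.** Let $n$ be the least codimension of a nonzero twisted sector. Then $H^n_{\rm tw}\neq0$ and $H^{<n}_{\rm tw}=0$. Since $g\in K_g$, we have $n\geq2$. In particular $H^0=R$, and $H^1$ consists of the invariant vector fields.

Let $J\subset R$ be the ideal of functions vanishing on all $V^g$ of codimension at least $n$. It has height $n$ and kills $H_{\rm tw}$. Let $E$ be the Euler vector field. *Weight* means eigenvalue of $[E,-]$. For $c,c'\in H^n_{\rm tw}$ and $f\in J$, we have
$$[R,c]=0,\qquad [c,c']=0,\qquad [fE,c]=0.\tag{2.2}$$
The first bracket lies in $H_{\rm tw}^{n-1}$. The second has degree $2n-1$ and codimension $2n$. The third vanishes by the Leibniz rule.

Fix a multiple $d$ of $|G|$ with $d>2N$ and $d\geq2|G|$. Let $W_1,\dots,W_m$ be a basis of the invariants of degree $d$. Put
$$B=\mathbb C[u_1,\dots,u_m],\qquad W=\sum u_iW_i,\qquad Q=(S\otimes B)/(\partial_1W,\dots,\partial_NW).$$
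Each $u_i$ has cohomological degree $2$. Write $Q=\bigoplus Q_j$, where $j$ is the polynomial degree in the $u_i$.

**Lemma 1.** *The $\partial_iW$ form a regular sequence, and $Q_j$ has no $J$-torsion for $j<n$. The $dW_i$ span the cotangent space of each $V^g$ at its general point.*

*Proof.* For $x\ne0$, the stabilizer of the line $\mathbb Cx$ acts on that line by a character. Let $V_x\subset V$ be the corresponding isotypic subspace.

Forms of degree $d$ have arbitrary first jets on the orbit of $[x]$ in $\mathbb P(V)$, since this orbit has at most $d/2$ points. By averaging, invariant forms realize all invariant jets. Because $|G|$ divides $d$, this says that the $dW_i(x)$ span $V_x^*$. So $dW(x)=0$ imposes $\dim V_x$ conditions on $u$.

There are finitely many subspaces $V_x$, and $x\in V_x$. Hence the zero locus of $dW$ in $V\times\mathbb C^m$, including the part over $x=0$, has dimension at most $m$. The sequence is therefore regular.

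The $j$-th strand of its Koszul complex is a free $S$-resolution of $Q_j$ of length at most $j$. By Auslander–Buchsbaum, the associated primes of $Q_j$ have height at most $j$. This gives the torsion statement. Finally, $V^g\subset V_x$ for general $x\in V^g$ when $V^g\neq0$. ∎

Let $\mathcal K=\mathcal K_{\rm un}\oplus\mathcal K_{\rm tw}$ be the cohomology algebra of $\mathsf C\otimes B$ with differential $[\mu+W,-]$, where $\mu$ is the multiplication of $A$. The Hochschild–Kostant–Rosenberg map is an $R\otimes B$-linear quasi-isomorphism
$$(S\otimes\textstyle\bigwedge V\otimes B,\ \pm\iota_{dW})^G\longrightarrow \mathsf C_{\rm un}\otimes B.\tag{2.3}$$
Thus $\mathcal K_{\rm un}=Q^G$, with $Q_j^G$ in degree $2j$. Let $\rho:\mathcal K\to Q^G$ be the projection.

Filtering by degree in $u$ shows two further facts. Each $\mathcal K^p_{\rm tw}$ is killed by a power of $J$. Also, setting $u=0$ identifies $\mathcal K^n_{\rm tw}$ with $H^n_{\rm tw}$. Write $\hat c\in\mathcal K^n_{\rm tw}$ for the class corresponding to $c$.

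Fix a space $Y=V^g$ of codimension $n$ whose sector is nonzero. Let $\mathfrak p\subset R$ be the prime of functions vanishing on $Y$. The *$Y$-component* of $c\in H^n_{\rm tw}$ is the family $(c_g)_{V^g=Y}$.

The next lemma is a form of the nondegeneracy of twisted-sector products known for Landau–Ginzburg orbifolds [Sh].

**Lemma 2.** *If $b\in H^n_{\rm tw}$ has nonzero $Y$-component, then there is $c'\in H^n_{\rm tw}$ with $\rho(\hat b\cup\hat c')\ne0$ in $Q_{\mathfrak p}$.*

*Proof.* Let $\check C$ be the stable Koszul complex on a system of parameters of $R_{\mathfrak p}$. Tensoring with it over $R$ computes local cohomology $H_{\mathfrak p}^\bullet$ after localization at $\mathfrak p$. Since $\mathfrak p$ is a minimal prime of $J$, the module $(\mathcal K_{\rm tw})_{\mathfrak p}$ is $\mathfrak p$-power torsion. Hence $\hat b$ lifts, within the same sectors, to
$$\tilde b\in H^n((\mathsf C_{\rm tw}\otimes B)\otimes_R\check C).$$

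Split (2.3) into Koszul strands. The untwisted component $\sigma$ of $\tilde b\cup\hat c'$ then lies in
$$\bigoplus_jH_{\mathfrak p}^{2n-2j}(Q_j^G).$$
Its $j=n$ component is $\rho(\hat b\cup\hat c')\in H^0_{\mathfrak p}(Q_n^G)\subset Q_{\mathfrak p}$. Setting $u=0$ maps the $j$-th summand to $H_{\mathfrak p}^{2n-j}(S\otimes\bigwedge^jV)$, which vanishes unless $j=n$. It therefore suffices to arrange that $\sigma|_{u=0}\ne0$.

The complex $S\otimes_R\check C$ has cohomology only in degree $n$. That cohomology is $M=\bigoplus_{Y'\in GY}M_{Y'}$, where $M_{Y'}$ is the top local cohomology at the generic point of $Y'$. Since $S$ has a finite free bimodule resolution, there is a quasi-isomorphism of right $\mathsf C$-modules
$$\mathsf C\otimes_R\check C\longrightarrow C^\bullet(S,M\rtimes G)^G[-n].$$
It sends $\tilde b|_{u=0}$ to an invariant element $\beta=\sum\beta_gg\in M\rtimes G$ commuting with $S$. We have $\beta\neq0$ because $b_{\mathfrak p}\ne0$. By invariance, its component $\beta^Y$ in $M_Y\rtimes G$ is nonzero.

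Commutation with $S$ says that the ideal of $V^g$ kills $\beta_g$. Let $G_Y$ be the pointwise stabilizer of $Y$. As a $G_Y$-module, the socle of $M_Y$ is $\mathbb C(Y)\otimes\det(V/Y)$. Thus $\beta^Y$ is a nonzero element of $U^{G_Y}$, where
$$U=\bigoplus_{V^g=Y}\mathbb C(Y)\otimes\det(V/Y).$$

The class $\sigma|_{u=0}$ is represented by the untwisted part of the cochain $\beta\,c'(-,\dots,-)$. Evaluate it antisymmetrically on $n$ linear equations of $Y$ and project to $M_Y$. The result is
$$\sum_{V^g=Y}\beta_g^Y\,c'_{g^{-1}}\ \in\ \mathbb C(Y)\otimes\det(V/Y)^{\otimes2}.$$
This formula defines a perfect $G_Y$-equivariant pairing on $U$. Since $\det^2=1$, it restricts to a perfect pairing on $U^{G_Y}$.

Finally, the $Y$-components of classes in $H^n_{\rm tw}$ span $U^{G_Y}$ over $\mathbb C(Y)$. This follows from (2.1) and Galois descent, since the setwise stabilizer of $Y$ modulo $G_Y$ acts faithfully on $Y$. Some $c'$ therefore pairs nontrivially with $\beta^Y$. ∎

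## 3. A vanishing lemma

The following is a vanishing statement for invariants of the vector fields $z^{l+1}\partial_z$, $l\geq1$, in the spirit of Gelfand–Fuks theory. Write $\mathbf e_i$ for the standard basis vectors of $\mathbb N^k$, where $\mathbb N=\mathbb Z_{\geq0}$.

**Lemma 3.** *Let $\alpha_1,\dots,\alpha_k,\nu\in\mathbb C$. Suppose that $\nu+\sum_{i\in I}(\alpha_i+j_i)\ne0$ for all $j\in\mathbb N^k$ and all $I\subset\{1,\dots,k\}$, including $I=\varnothing$. Let $p$ be a function from $\mathbb N^k$ to a complex vector space such that*
$$\sum_i(\alpha_i+j_i)\big(p(j+l\mathbf e_i)-p(j)\big)=\nu\,p(j)\qquad(j\in\mathbb N^k,\ l\geq1).\tag{3.1}$$
*Then $p=0$.*

*Proof.* We first show, using only $\nu\ne0$, that $p(j)=0$ when all $j_i\ge2$. Define a linear map $P$ on $\mathbb C[z_1,\dots,z_k]$ by $P(z^j)=p(j)$. Equation (3.1) says that $P$ kills the image of
$$M_l=\sum_i(z_i^l-1)(z_i\partial_{z_i}+\alpha_i)-\nu.$$
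Write $q(\zeta)=(\zeta-1)\prod_i(\zeta-z_i)^2=\sum_lq_l\zeta^l$. Both $q$ and $\partial q/\partial z_i$ vanish at $\zeta=1$ and at $\zeta=z_i$. Hence, for every polynomial $\Psi$,
$$\sum_{l\ge1}M_l(q_l\Psi)=\nu q_0\Psi=-\nu(z_1\cdots z_k)^2\Psi.$$
This proves the first claim.

Next we show by induction on $|I|$ that $p(j)=0$ whenever $j_i\ge2\cdot3^{|I|}$ for all $i\notin I$. The first claim is the case $I=\varnothing$.

For $I\neq\varnothing$, put $L=2\cdot3^{|I|-1}$ and fix $j^0$ with $j_i^0\ge L$ for $i\notin I$. Consider (3.1) with $L\mid l$, at the points $j=j^0+Lj'$ where $j'\in\mathbb N^k$ is supported outside $I$. The terms $p(j+l\mathbf e_i)$ with $i\in I$ vanish by induction. After division by $L$, we obtain an equation of the form (3.1) in $j'$, with nonzero constant
$$L^{-1}\Big(\nu+\sum_{i\in I}(\alpha_i+j^0_i)\Big).$$
By the first claim, $p$ vanishes when every coordinate of $j'$ outside $I$ equals $2$. This completes the induction. Taking $I=\{1,\dots,k\}$ proves the lemma. ∎

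## 4. Proof of Theorem A

Suppose that $\mathsf C$ is formal and $H_{\rm tw}\ne0$. Formality will give a deformed cup product that is invariant under all the vector fields $fE$ with $f\in J$. Lemma 3 will then force the product in Lemma 2 to vanish.

### 4.1. Choice of classes

Choose a homogeneous $c\in H^n_{\rm tw}$ with nonzero $Y$-component. If $Y=0$, its weight is $-n$. Otherwise, multiply it by a homogeneous element of $R\setminus\mathfrak p$ to make its weight positive.

Let $N_Y$ be the setwise stabilizer of $Y$, and let $E_Y$ be the Euler field of an $N_Y$-stable complement to $Y$. Choose a homogeneous $N_Y$-invariant polynomial $\psi$ with $\psi|_Y\ne0$ that vanishes to second order on every other $V^g$ of codimension at least $n$. Put
$$v=\sum_{\gamma\in G/N_Y}\gamma(\psi E_Y)\in H^1,\qquad b=[v,c].$$
Then $v(R)\subset J$. The $Y$-component of $b$ is $-n\psi|_Y$ times that of $c$, so it is nonzero.

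By Lemma 2, choose a homogeneous $c'\in H^n_{\rm tw}$ with
$$\rho(\hat b\cup\hat c')\ne0\quad\text{in }Q_{\mathfrak p}.\tag{4.1}$$
If $Y\ne0$, make its weight positive as before. The weights $\omega,\omega'$ of $c,c'$ now satisfy
$$\omega'\text{ and }\omega+\omega'\text{ are nonzero and at least }-2n.\tag{4.2}$$

### 4.2. The product supplied by formality

Choose an $L_\infty$ quasi-isomorphism $\varphi:H\to\mathsf C$ inducing the identity on cohomology.

Let $D$ be any commutative $\mathbb C$-algebra graded in nonnegative even degrees. Put $\Lambda=D[s]/(s^2)$, with $|s|=2-n$. For any $W'\in R\otimes D^2$, the element $\pi=W'+sc$ is Maurer–Cartan in $H\otimes\Lambda$ by (2.2). Put
$$\mu_\pi=\mu+\sum_{k\ge1}\frac{\varphi_k(\pi,\dots,\pi)}{k!},\qquad d\varphi_\pi(a)=\sum_{k\ge0}\frac{\varphi_{k+1}(\pi,\dots,\pi,a)}{k!}.$$
These sums are finite, because $s^2=0$ and $\varphi_k$ lowers total Hochschild degree by $2k-2$. We have $[\mu_\pi,\mu_\pi]=0$, and
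$$d\varphi_\pi:(H\otimes\Lambda,[\pi,-])\longrightarrow(\mathsf C\otimes\Lambda,[\mu_\pi,-])$$
is a chain map. It is a quasi-isomorphism, as one sees from the filtration by powers of $(D^{>0},s)$, which is finite in each degree.

The right side has the $\Lambda$-bilinear cup product $\pm\mu_\pi\{a,a'\}$, defined by braces [GJ]. Transport it to a product $*$ on the cohomology $\mathcal H(\pi)$ of the left side. This product is natural in $\Lambda$.

**Lemma 4.** *Let $\xi\in H^1$ and $\varepsilon^2=0$. Over $\Lambda[\varepsilon]$, the isomorphism*
$$1+\varepsilon[\xi,-]:\mathcal H(\pi)\to\mathcal H(\pi'),\qquad \pi'=\pi+\varepsilon[\xi,\pi],$$
*preserves $*$.*

*Proof.* Put $\beta=d\varphi_\pi(\xi)$. Since $d\varphi_\pi$ is a chain map,
$$\mu_{\pi'}=\mu_\pi+\varepsilon[\beta,\mu_\pi].$$
By the brace identities, $1+\varepsilon[\beta,-]$ intertwines the two cup products up to the homotopy $\pm\varepsilon\beta\{a,a'\}$.

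Now apply the displayed identity to the Maurer–Cartan element $\pi+\eta a$, where $a$ is a cocycle and $\eta$ is a square-zero variable of degree $2-|a|$. The coefficient of $\eta$ shows that $d\varphi_{\pi'}(a+\varepsilon[\xi,a])$ and $(1+\varepsilon[\beta,-])d\varphi_\pi(a)$ differ by a coboundary. ∎

Projection to $H^0=R$ induces a map
$$\chi:\mathcal H(\pi)\longrightarrow(S\otimes\Lambda)/(\partial_1W',\dots,\partial_NW').$$
By (2.2), $c'$ and all elements of $R$ are cocycles. For $\mathbf h=(h_1)$ or $\mathbf h=(h_1,h_2)$ with entries in $R$, define respectively
$$\Theta(\mathbf h;W')=\chi(h_1*c')\quad\text{or}\quad\chi\big(h_2*(h_1*c')\big).$$
Write $\Theta=\Theta_0+s\Theta_1$. The coefficients $\Theta_0$ and $\Theta_1$ have cohomological degrees $n$ and $2n-2$. In particular $\Theta_0=0$ if $n$ is odd.

Suppose that $[\xi,c]=\tau c$ and $[\xi,c']=\tau'c'$ for scalars $\tau,\tau'$. Lemma 4 and naturality under $s\mapsto(1+\varepsilon\tau)s$ give
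$$(1+\varepsilon\xi)\Theta_\delta(\mathbf h;W')=\big(1+\varepsilon(\tau'+\delta\tau)\big)\,\Theta_\delta(\mathbf h+\varepsilon\xi\mathbf h;\,W'+\varepsilon\xi W')\tag{4.3}$$
for $\delta=0,1$, modulo the partial derivatives of $W'+\varepsilon\xi W'$.

**Proposition 5.** *Take $D=B$ and $W'=W$. If the entries of $\mathbf h$ are homogeneous of degree greater than $2n$, then $\Theta(\mathbf h;W)=0$.*

*Proof.* Fix $\delta\in\{0,1\}$, with $n$ even if $\delta=0$. Then $\Theta_\delta(\mathbf h;W)\in Q_q$, where $q=n/2$ or $q=n-1$. By Lemma 1, it suffices to show that this element vanishes in $F=Q[f^{-1}]$ for each nonzero homogeneous $f\in J$. Put $e=\deg f>0$.

Regard $F$ as concentrated in degree zero. Let $x\in V(F)$ be the tautological point, and let $w\in R\otimes F$ be obtained from $W$ by sending the $u_i$ to their images in $F$. Then $dw(x)=0$. By homogeneity and Euler's identity, both $w$ and $dw$ vanish at $\lambda x$, where $\lambda$ is an indeterminate.

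Take
$$D=F[t_0,\dots,t_L],\qquad |t_j|=2,\qquad W'=\sum_jt_jf^jw.$$
Then $dW'(\lambda x)=0$, so $\Theta_\delta$ can be evaluated at $\lambda x$. Let $r$ be the length of $\mathbf h$ and put $k=r+q$. Write
$$\Theta_\delta(f^{j_1}h_1,\dots,f^{j_r}h_r;W')(\lambda x)=\sum_{j_{r+1},\dots,j_k}P(j_1,\dots,j_k)\,t_{j_{r+1}}\cdots t_{j_k},$$
with $P(j)\in F[\lambda]$ symmetric in the last $q$ indices. By naturality, $P(j)$ does not depend on $L$, so it is defined for all $j\in\mathbb N^k$.

Put $a_i=\deg h_i+ej_i$ for $i\le r$, and $a_i=d+ej_i$ for $i>r$. Put $\nu=\omega'+\delta\omega$. Apply (4.3) first to $\xi=E$. Then apply it to $\xi=f^lE$ with $l\geq1$, for which $\tau=\tau'=0$ by (2.2). The coefficients of $\varepsilon$ give
$$\lambda\partial_\lambda P(j)=\Big(\nu+\sum_ia_i\Big)P(j),\qquad f(x)^l\lambda^{le}\,\lambda\partial_\lambda P(j)=\sum_ia_iP(j+l\mathbf e_i).$$
Therefore $p(j)=f(x)^{-\sum j_i}P(j)|_{\lambda=1}$ satisfies
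$$\sum_ia_i\big(p(j+l\mathbf e_i)-p(j)\big)=\nu p(j).$$
After division by $e$, this is (3.1). The hypothesis of Lemma 3 holds by (4.2), since every $a_i>2n$. Thus $p(0)=0$. By naturality, $p(0)$ is the image of $\Theta_\delta(\mathbf h;W)$ in $F$. ∎

### 4.3. The contradiction

Work with $D=B$. Write $\mathcal H=\mathcal H(W+sc)$, and let $\mathcal H_0$ be the cohomology of $(H\otimes B,[W,-])$. There is an exact sequence
$$\mathcal H_0\xrightarrow{\pm[c,-]}\mathcal H_0\xrightarrow{\ s\ }\mathcal H\longrightarrow\mathcal H_0.\tag{4.4}$$
Setting $s=0$ gives a multiplicative $B$-linear isomorphism $\Phi=d\varphi_W:(\mathcal H_0,*)\to\mathcal K$. For degree reasons, $\Phi$ is the identity on the untwisted summands $Q^G$. Moreover,
$$\Phi(b)=\hat b+a,\qquad\Phi(c')=\hat c'+a',$$
with $a,a'\in Q^G$ of cohomological degree $n$.

**Step 1: $a'=0$.** Let $h\in J$ be homogeneous of degree greater than $2n$. Since $h\hat c'=0$, the image of $h*c'$ in $\mathcal H_0$ is $ha'$. Proposition 5 gives $ha'=0$. This holds for all such $h$, so $a'=0$ by Lemma 1. By (4.4), we can write
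$$h*c'=s\,y_h,\qquad y_h\in\mathcal H_0^{2n-2}.$$

**Step 2: $\rho\Phi(y_h)=0$.** Let $f$ be homogeneous, of degree greater than $2n$, and in a power of $J$ that kills $\mathcal K^{2n-2}_{\rm tw}$. Then
$$\Phi(f*y_h)=f\Phi(y_h)=f\rho\Phi(y_h)\in Q^G.$$
Hence $f\rho\Phi(y_h)=\Theta_1(h,f;W)$, which is zero by Proposition 5. Since $\rho\Phi(y_h)\in Q_{n-1}$, Lemma 1 proves the claim.

**Step 3: multiplication by $s$ is injective on $\mathcal H_0^{2n}$.** By (4.4), we must show that $[c,\mathcal H_0^{n+1}]=0$. Untwisted classes are represented in $R\otimes B$ and commute with $c$. A twisted class is an element $z\in H^{n+1}_{\rm tw}$ commuting with all the $W_i$. Its codimension-$n$ components are vector fields on the spaces $V^g$ that kill every $W_i$, so they vanish by Lemma 1. Thus $[c,z]$ has degree $2n$ and codimension $2n+1$, and is zero.

**Step 4.** Put $h_i=v(W_i)$. These are homogeneous elements of $J$ of degree greater than $2n$. The coboundary $[W+sc,v]$ gives the relation
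$$\sum_iu_ih_i=\pm s\,b\qquad\text{in }\mathcal H.$$
Multiply by $c'$ and use Step 3 to obtain $\sum_iu_iy_{h_i}=\pm\, b*c'$ in $\mathcal H_0$. Steps 1 and 2 now give
$$0=\rho\Phi(b*c')=\rho\big((\hat b+a)\cup\hat c'\big)=\rho(\hat b\cup\hat c').$$
This contradicts (4.1) and proves Theorem A. ∎

## 5. Proof of Theorem B

Put $G=\langle g\rangle$, $A=k[x,y,z]\rtimes G$ and $R=k[x,y,z]^G$. Give $x,y$ weight $1$, give $z,g$ weight $0$, and give $\hbar$ weight $2$. Formula (2.1) holds here because $2$ is invertible.

Write a bivector as $(C,U,T)=(\{x,y\},\{z,x\},\{z,y\})$. Its Jacobiator is
$$\operatorname{Jac}(C,U,T)=UC_x+TC_y-C(U_x+T_y)+UT_z-TU_z.\tag{5.1}$$
In particular, $\pi=(x^4,xy^2,y^3)$ is a Poisson bivector of weight $2$.

The class in Theorem B is $\Pi=\pi+c$, where $c=g\,\partial_x\wedge\partial_y$. The twisted sector is concentrated in weight $-2$, so $[\pi,c]=0$. There are no classes of weight below $-2$, so $[c,c]=0$. Thus $[\Pi,\Pi]=0$.

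We will use that skew biderivations of $R$ are the same as invariant polynomial bivectors. Indeed, they lift to the free locus, whose complement has codimension two. Their weights are at least $-2$, and those of weight $-2$ have the form $(f(z),0,0)$. The linearization of (5.1) at $\pi$ sends
$$(f(z),0,0)\longmapsto-4y^2f(z).\tag{5.2}$$

Define the graded commutative algebra
$$\mathcal Z=k[\hbar,z,X,Y,Z]/(XZ-Y^2+\hbar^2/4),$$
where $X,Y,Z$ have weight $2$. Sending them to $x^2,xy,y^2$ identifies $\mathcal Z/\hbar^2$ with $R[\hbar]/\hbar^2$. Theorem B follows from the next two lemmas.

**Lemma 6.** *If $\Pi$ has a quantization, then $\mathcal Z$ has a $k[\hbar]$-linear Poisson bracket of weight $2$ that reduces to $\pi$ modulo $\hbar$.*

*Proof.* Consider the graded algebra
$$\mathsf H=\big(k[\hbar,z]\langle x,y\rangle\rtimes G\big)/([x,y]-\hbar g),$$
with $z$ central. The ordered monomials $x^ay^bz^jg^\delta$ form a $k[\hbar]$-basis, by the PBW theorem [EG, SW] or directly by the diamond lemma. The elements $X=x^2$, $Y=(xy+yx)/2$ and $Z=y^2$ are central, and
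$$XZ=(xy)(yx)=Y^2-\hbar^2/4.$$
Put $e=(1+g)/2$. Multiplication by $e$ gives a map $\mathcal Z\to e\mathsf He$. It is an isomorphism because it is one modulo $\hbar$, and both sides are graded and free over $k[\hbar]$.

Choose a graded, $k[z]$-linear, $kG$-bimodule splitting $A\to\mathsf H/\hbar^2$ extending the algebra map $R\to\mathcal Z/\hbar^2\subset\mathsf H/\hbar^2$. It gives a cocycle $\kappa$ of weight $-2$ representing $c$, with $\kappa(R,R)=0$.

Let $\mathcal A=(A[[\hbar]],\star)$ quantize $\Pi$. Since $kG$ is separable, we may assume after an equivalence that the $kG$-bimodule structure is undeformed and that the first-order cocycle is $\pi/2+\kappa$. Modulo $\hbar^2$, we then have
$$[x,y]=\hbar(g+x^4),\qquad[z,x]=\hbar xy^2,\qquad[z,y]=\hbar y^3.\tag{5.3}$$

Ordered $\star$-monomials times powers of $\hbar$ form a topological basis of $\mathcal A$. Let $F^p$ be the closed span of those of weight at least $p$. Reordering a word never lowers its weight, and each correction term has an additional factor $\hbar$. Hence $F^p\star F^q\subset F^{p+q}$. By (5.3), $\operatorname{gr}\mathcal A=\mathsf H$.

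The algebra $\mathcal B=e\mathcal Ae=R[[\hbar]]e$ therefore has $\operatorname{gr}\mathcal B=\mathcal Z$. Its product is $rr'+\frac\hbar2\pi(r,r')+O(\hbar^2)$. Write
$$\hbar^{-1}[-,-]=\pi+\hbar\pi_1+O(\hbar^2).$$
The symmetrized product is undeformed modulo $\hbar^2$, and commutators act on it by derivations. So $\pi+\hbar\pi_1$ is a Poisson bracket on $R[\hbar]/\hbar^2$. By (5.2), $\pi_1$ has no component of weight $-2$.

Since $\mathcal Z$ is commutative and evenly graded, commutators in $\mathcal B$ raise the filtration by at least $2$. Thus $\hbar^{-1}[-,-]$ induces a bracket of weight $0$ on $\mathcal Z$. Modulo $\hbar^2$, the filtration is the ordinary weight filtration, so this bracket is divisible by $\hbar^2$.

If it were nonzero, dividing by the largest possible power of $\hbar$ would give a nonzero skew biderivation of $R$ of weight at most $-4$. There is none. Hence $\hbar^{-1}[-,-]$ raises the filtration by at least $2$. It induces the required bracket on $\mathcal Z$. ∎

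**Lemma 7.** *No Poisson bracket as in Lemma 6 exists.*

*Proof.* Put $\epsilon=\hbar^2/4$. Embed $\mathcal Z$ in the commutative algebra $k[\hbar,x^{\pm1},y,z]$ by
$$X=x^2,\qquad Y=xy,\qquad Z=y^2-\epsilon x^{-2}.$$
The target is étale over $\mathcal Z[X^{-1}]$, so biderivations extend uniquely to it. Consider
$$\tilde\pi=\big(x^4,\ \ xy^2+\epsilon x^{-1},\ \ y^3-3\epsilon yx^{-2}\big).$$
This bivector has weight $2$ and preserves $\mathcal Z$. Indeed, its brackets are
$$\{X,Y\}=2X^3,\qquad\{X,Z\}=4X^2Y,\qquad\{Y,Z\}=2X^2Z,$$
$$\{z,X\}=2Y^2+2\epsilon,\qquad\{z,Y\}=2YZ,\qquad\{z,Z\}=2Z^2.$$
Formula (5.1) gives
$$\operatorname{Jac}(\tilde\pi)=8\epsilon x^2=2\hbar^2x^2.$$

Suppose $P$ is a bracket as in Lemma 6. Then $(P-\tilde\pi)/\hbar$ is a biderivation of $\mathcal Z$. Reducing it modulo $\hbar^2$ shows that
$$P=\tilde\pi+\hbar(C,U,T)+\hbar^2(f(z),0,0)+O(\hbar^3),$$
where $(C,U,T)$ is a *polynomial* bivector of weight $0$. Write $U=ax+by$ and $T=px+qy$, with $a,b,p,q\in k[z]$.

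The coefficient of $\hbar$ in $\operatorname{Jac}(P)=0$ reads
$$-2y^2C+4x^3U-(a+q)x^4+y^2(xT_z-yU_z)=0.$$
Reducing modulo $y^2$ gives $b=0$ and $q=3a$. Therefore
$$(C,U,T)=\big(\tfrac12p'x^2+a'xy,\ \ ax,\ \ px+3ay\big).$$
Substituting in (5.1), we find
$$\operatorname{Jac}(C,U,T)=(ap'+pa'-2ap'+ap'-pa')x^2+(1+3-4+3-3)aa'xy=0.$$
By (5.2), the coefficient of $\hbar^2$ in $\operatorname{Jac}(P)$ is then
$$2x^2-4y^2f(z).$$
This is nonzero, a contradiction. ∎

## 6. Proof of Theorem C

We adapt the Bogomolov–Tian–Todorov argument, using Deligne's method of comparing lengths. For noncommutative versions of that argument, see [TV, I, Tu].

Put $N=\dim X$, $K=\mathbb C((\hbar))$, $B_0=\mathcal O(X)\rtimes G$ and $B=\mathcal O_\hbar[\hbar^{-1}]\rtimes G$. As in [DE], Hochschild complexes are completed $\hbar$-adically before $\hbar$ is inverted. Let
$$\beta=\dim\Big(\bigoplus_gH^\bullet(X^g,\mathbb C)\Big)^G.$$
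We use three known results.

**(a)** Both $HH_\bullet(B)$ and $HH^\bullet(B)\cong H^\bullet_{CR}(X/G)\otimes K$ have total dimension $\beta$ over $K$. Also $HH_N(\mathcal O_\hbar[\hbar^{-1}])\ne0$ [DE].

**(b)** Periodic cyclic homology satisfies $\dim HP_0(B_0)+\dim HP_1(B_0)=\beta$ [Ba].

**(c)** For a deformation of $B_0$ over an Artinian local $\mathbb C$-algebra $O$, the $O$-linear periodic cyclic homology is isomorphic to $HP_\bullet(B_0)\otimes O$.

Statement (c) follows from [Ts, Theorem 1]. That theorem extends the action of the Hochschild dg Lie algebra $\mathfrak g$ on negative cyclic chains to a $u$-linear $L_\infty$ action of $(\mathfrak g[u,\varepsilon],\delta+u\partial_\varepsilon)$, where $\varepsilon$ is odd. After inverting $u$, this dg Lie algebra is acyclic. Every nilpotent Maurer–Cartan element therefore twists the periodic complex trivially.

**Step 1: a fundamental class.** Some degree-$N$ Hochschild cycle of $\mathcal O_\hbar$ has nonzero reduction in $HH_N(\mathcal O(X))=\Omega^N(X)$. Otherwise, every cycle would be homologous to $\hbar$ times a cycle. By completeness every cycle would be a boundary, contrary to (a).

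This reduction is killed by the Brylinski differential. On top forms, that differential is identified with $d:\mathcal O(X)\to\Omega^1(X)$ by symplectic duality [Br]. So the reduction is a nonzero constant multiple of the Liouville form.

Average the cycle over $G$ and regard it as a cycle $\eta$ of $\mathcal O_\hbar\rtimes G$. Modulo $\hbar$, cap product with $\eta$ is the duality isomorphism [VdB]
$$HH^p(\mathcal O(X),B_0)^G\cong HH_{N-p}(\mathcal O(X),B_0)^G.$$
The two sides are $HH^p(B_0)$ and $HH_{N-p}(B_0)$. By completeness, cap product with $\eta$ is a quasi-isomorphism over $\mathbb C[[\hbar]]$, and hence over $K$.

**Step 2: dimensions do not jump.** Let $B_r$ be any deformation of $B$ over $K[t]/t^r$. We claim that its Hochschild cohomology relative to $K[t]/t^r$ satisfies
$$\dim_KHH^\bullet(B_r)=r\beta.\tag{6.1}$$

After rescaling $t$ by a power of $\hbar$, the algebra $B_r$ comes from a deformation $B_O$ of $B_0$ over $O=\mathbb C[[\hbar]][t]/t^r$. Put $O_a=O/\hbar^a$. The relative Hochschild homology of $B_{O_a}$ vanishes above degree $N$, because that of $B_0$ does. For $j>N$, statement (c) therefore gives
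$$HC_j(B_{O_a})=HP_j(B_{O_a})\cong HP_j(B_0)\otimes O_a.$$

The maps $HC_j(B_{O_{a+1}})\to HC_j(B_{O_a})$ are surjective. This follows by counting dimensions in the long exact sequence for $0\to O_1\to O_{a+1}\to O_a\to0$. The groups are finite-dimensional, so homology commutes with the inverse limit. Thus $HC_j(B_O)$ is free over $\mathbb C[[\hbar]]$ of rank $r\dim HP_j(B_0)$.

Inverting $\hbar$ and using (a) and (b), we obtain
$$r\beta=\dim_K\big(HC_j(B_r)\oplus HC_{j+1}(B_r)\big)\le\dim_KHH_\bullet(B_r)\le r\beta.$$
The first inequality comes from the Hochschild-to-cyclic spectral sequence. The second comes from the $t$-adic spectral sequence, which must therefore degenerate. So $\eta$ lifts to $HH_N(B_r)$. Cap product with the lift is a quasi-isomorphism, since it is one modulo $t$. This proves (6.1).

**Step 3: obstructions vanish.** Give $HH^\bullet(B)$ a minimal $L_\infty$ structure $(l_j)$ modelling the Hochschild dg Lie algebra. Let $a\in HH^2(B)$, and suppose that $ta$ is Maurer–Cartan modulo $t^r$. This is automatic for $r=2$.

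The Hochschild cohomology of the corresponding deformation is computed by $HH^\bullet(B)\otimes K[t]/t^r$, with differential
$$\sum_{j\ge1}\frac{t^j}{j!}\,l_{j+1}(a,\dots,a,-).$$
This complex has dimension $r\beta$, so its differential is zero by (6.1). In particular $l_r(a,\dots,a)=0$, and $ta$ is Maurer–Cartan modulo $t^{r+1}$.

By induction, $l_{j+1}(a,\dots,a,-)=0$ for all $j\geq1$ and all $a\in HH^2(B)$. Both the Maurer–Cartan equation and the gauge action on $HH^2(B)$ are therefore trivial. The deformation functor is represented by the formal neighbourhood of $0$ in $HH^2(B)=H^2_{CR}(X/G)\otimes K$. ∎
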